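# A Moreira–Yoccoz theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nassiri and Zareh Bidaki constructed, for all $p,q\in(0,d)$ with $p+q>d$, a pair of regular Cantor sets in $\mathbb R^d$ of dimensions $p,q$ with $C^{1+\alpha}$-stable intersection. We prove that *every* intersecting pair of smooth regular Cantor sets whose upper box dimensions sum to more than $d$ is a $C^\infty$ limit of stably intersecting pairs. No conformality, bunching or domination is assumed. We also disprove their self-intersection conjecture for $d\ge3$ and prove a corrected version for all $d$.

## 1. Results

We use the definitions of [NZ1]. A $C^r$ *regular Cantor set* $K\subset\mathbb R^d$ is the maximal invariant set of an expanding $C^r$ Markov map $g$. This map is defined near finitely many disjoint compact connected pieces, and its subshift is mixing. Two such sets are close if their maps are close. A pair has *$C^{1+\alpha}$-stable intersection* if every sufficiently $C^{1+\alpha}$-close pair intersects. This is impossible when $\overline{\dim}_BK+\overline{\dim}_BK'<d$, because $K-K'$ is then a null set.

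**Previous results.** For $d=1$, Moreira and Yoccoz [MY] proved that pairs with a stably intersecting translate are dense among pairs with dimension sum greater than $1$. Araújo, Moreira and Zamudio [AMZ] proved the analogue within the class of conformal Cantor sets in $\mathbb C$.

For general Cantor sets in dimension $d\ge2$, the known results are criteria and examples. Asaoka [As] constructed $C^1$-stable intersections using blenders. Nassiri and Zareh Bidaki gave a criterion for bunched sets [NZ1]. They used it to construct a stably intersecting pair with any prescribed dimensions $p,q\in(0,d)$ such that $p+q>d$ [NZ2, Theorem A].

**New results.** Let $\nu$ be an ergodic measure on $K$, with entropy $h_\nu$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$. Let $\sigma_\nu:[0,d]\to\mathbb R$ interpolate linearly between the values $\sigma_\nu(m)=\chi_1+\dots+\chi_m$, $0\le m\le d$. Put
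$$\dim_LK=\sup\{s\in[0,d]: h_\nu\ge\sigma_\nu(s)\text{ for some ergodic }\nu\}.$$
By the subadditive variational principle [CFH], this is the singularity dimension of $K$, capped at $d$. Feng and Simon [FS, Theorem 1.3] proved that $\overline{\dim}_BK\le\dim_LK$.

Call $K$ *locally self-similar* if $g$ is a similarity near each point of $K$. Throughout, $d\ge1$, $r\in\{2,3,\dots,\infty\}$ and $\alpha\in(0,1)$.

**Theorem A.** *Let $K,K'\subset\mathbb R^d$ be $C^r$ regular Cantor sets with $K\cap K'\ne\emptyset$ and*
$$\dim_LK+\dim_LK'>d.\tag{1}$$
*(This holds whenever $\overline{\dim}_BK+\overline{\dim}_BK'>d$.) Then arbitrarily $C^r$-close to $(K,K')$ there is a pair of $C^\infty$ regular Cantor sets with $C^{1+\alpha}$-stable intersection.*

*If $K,K'$ are locally self-similar, the new sets can be chosen locally self-similar, with exactly the same dimensions as $K,K'$.*

Applied to $d$-th powers of central Cantor sets of dimensions $p/d$ and $q/d$, the last assertion gives [NZ2, Theorem A]. The theorem fails for $\alpha=0$, already when $d=1$ [Mo].

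Call $t$ a *stable translation* if $(K,K'+t)$ has $C^{1+\alpha}$-stable intersection.

**Corollary B.** *The set of $C^r$ pairs satisfying (1) is open. Pairs admitting a stable translation form an open dense subset of it. For a residual subset, stable translations are dense in $K-K'$; in particular, $K-K'$ is the closure of its interior.*

Conjecture 1.1 of [NZ2] states that every $K$ with $\dim_HK>d/2$ is $C^\infty$-approximated by sets $\tilde K$ for which $(\tilde K,\tilde K)$ has stable intersection in some regularity greater than $1$.

**Theorem C.** *(i) This conjecture is false for every $d\ge3$, even for bunched affine sets.*

*(ii) For every $d$, if $\dim_LK>d/2$, there are $\tilde K$ arbitrarily $C^r$-close to $K$ and $t$ arbitrarily small such that $(\tilde K,\tilde K+t)$ has $C^{1+\alpha}$-stable intersection.*

We do not treat equality in (1) or the holomorphic category. In the self-similar case, the new maps are similarities only on the pieces of a refined Markov partition.

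**Method.** As in [MY] (see also [MS]), we find a recurrent set of configurations by combining a Marstrand-type estimate with a random perturbation. Our configurations are $d$-dimensional discs in $\mathbb R^d\times\mathbb R^d$, obtained by pulling back the diagonal. Two features remove the need for conformality.

First, we keep only one singular value of the relative position of the two sets bounded. We control the discs through the $d$-th exterior power of the derivative.

Second, we make three independent perturbations along disjoint families of words. The first gives an energy bound. The second gives a Marstrand estimate for every disc that can occur, which replaces the scale recurrence lemma of [MY]. The third gives recurrence.

## 2. Subsystems and their perturbations

It suffices to treat finite $r$. Fix $\lambda<1$ such that inverse branches of $g$, and of nearby maps, are $\lambda$-Lipschitz on small balls meeting $K$. We use only balls so small that orbits staying this near $K$ lie in the Cantor set, also after perturbation.

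The first lemma is a version of Katok's horseshoe construction; compare [KM, ACW, CPZ].

**Lemma 1.** *Let $\nu$ be ergodic with $h_\nu>0$, and let $\varepsilon>0$. There are a small closed ball $U$, an integer $L$, inverse branches $f_a:U\to\operatorname{int}U$ $(a\in\mathcal A)$ of $g^L$, and an open set $\mathcal O\subset GL_d(\mathbb R)$ containing all $Df_a(x)$, such that:*

*(a) $\#\mathcal A\ge3+e^{(h_\nu-\varepsilon)L}$;*

*(b) for $\mathsf B_1,\dots,\mathsf B_j\in\mathcal O$ and $0\le m\le d$,*
$$e^{-(\sigma_\nu(m)+\varepsilon)jL}\le\|\Lambda^m(\mathsf B_1\cdots \mathsf B_j)\|\le e^{-(\sigma_\nu(m)-\varepsilon)jL};$$

*(c) the sets $f_a(U)$ are disjoint, and $g^j(f_aU)$ meets none of them for $0<j<L$.*

*Proof.* Lift $\nu$ to the space of two-sided orbits $\mathbf x=(x_j)$, and let $S$ be the backward shift. Take $\varepsilon_1\ll\varepsilon$ small, with $e^{2\varepsilon_1}\lambda<1$.

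For each $m$, apply Oseledets–Pesin reduction [KM] to the cocycle $\Lambda^mDg(x_{-1})^{-1}$. It gives an invariant splitting $E\oplus F$, with $F$ possibly zero, and measurable norms $\|v\|_{\mathbf x}=\max(\|v_E\|_{\mathbf x},\|v_F\|_{\mathbf x})$. The cocycle multiplies norms by a factor within $e^{\pm\varepsilon_1}$ of $e^{-\sigma_\nu(m)}$ on $E$, and by at most $e^{-\sigma_\nu(m)-3\varepsilon_1}$ on $F$. The norms are within a factor $\ell(\mathbf x)$ of the Euclidean norm, where $\ell(S\mathbf x)\le e^{\varepsilon_1}\ell(\mathbf x)$.

Fix $\ell_0$ so that $\{\ell\le\ell_0\}$ has positive measure. Suppose $\ell(\mathbf x)\le\ell_0$ and $|y-x_0|\le2r_0$, and follow the backward orbit of $y$ that shadows $\mathbf x$. In the adapted norms, the $j$-th matrix differs from the one along $\mathbf x$ by $O(r_0\lambda^j\ell_0^2e^{2\varepsilon_1j})=O(r_0)$. For small $r_0$, each such matrix therefore:

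- has norm at most $e^{-\sigma_\nu(m)+2\varepsilon_1}$;
- maps the wide cone $\|v_F\|\le\|v_E\|$ into the narrow cone $\|v_F\|\le e^{-\varepsilon_1}\|v_E\|$;
- multiplies norms in the wide cone by at least $e^{-\sigma_\nu(m)-2\varepsilon_1}$.

Choose a set $Z\subset\{\ell\le\ell_0\}$ of positive measure on which the splittings and norms are nearly constant. Then, for each $m$, a fixed closed cone $\mathcal C_m$ lies in all wide cones over $Z$ and strictly contains all narrow ones. Shrink $Z$ so that $x_0$ is always within $r_0/2$ of a fixed point $z$. By the Shannon–McMillan–Breiman theorem, we may also require the $L$-cylinder of $x_0$ to have measure at most $e^{-(h_\nu-\varepsilon_1)L}$ for all $L\ge L_0$.

By the ergodic theorem, $\nu(Z\cap S^{-L}Z)\ge\nu(Z)^2/2$ for arbitrarily large $L$. Each orbit in this intersection gives an inverse branch of $g^L$ mapping $U=\bar B(z,r_0)$ into its interior. Each branch corresponds to a single $L$-cylinder. Hence there are at least $\frac12\nu(Z)^2e^{(h_\nu-\varepsilon_1)L}$ distinct branches, and they have disjoint images.

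Let $\mathcal O$ consist of the matrices $\mathsf B$ such that, for each $m$, the map $\Lambda^m\mathsf B$ sends $\mathcal C_m\setminus0$ into $\operatorname{int}\mathcal C_m$, multiplies lengths there by more than $e^{-(\sigma_\nu(m)+\varepsilon)L}$, and has norm less than $e^{-(\sigma_\nu(m)-\varepsilon)L}$. For large $L$ this gives (a), with exponential room to spare, and (b).

To obtain (c), we may use words of a fixed length as new letters, replacing $\mathcal O$ by the corresponding set of products. Among the fixed points of words in $\mathcal A^j$, at most $jL(\#\mathcal A)^{\lceil j/2\rceil}$ have minimal $g$-period less than $jL$. After passing to a large power, some letter $*$ therefore has a fixed point $q$ of minimal period exactly $L$.

Delete the at most $L-1$ other letters whose fixed points lie on the orbit of $q$. Let $\Lambda$ be the limit set of the remaining letters. Then $q\notin g^i\Lambda$ for $0<i<L$, since otherwise $g^{L-i}q$ would be another fixed point of $g^L$ in $\Lambda$.

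Choose a closed ball $U_1\subset U$ about $q$ of radius less than half the distance from $q$ to $\bigcup_{0<i<L}g^i\Lambda$. Choose $R$ with $f_*^R(U)\subset\operatorname{int}U_1$. Take $U_1$ as the new ball, and the words $*^Ra_1\cdots a_j$ with all $a_i\ne*$ as the new letters. Their images lie in $f_*^R(U)$.

At intermediate times not divisible by $L$, the iterated images miss $U_1$, because inverse branches contract. At intermediate times divisible by $L$, they miss $f_*^R(U)$, because a proper suffix has a letter other than $*$ among its first $R$ letters. This is (c), and (a) holds for large $j$. ∎

These conclusions persist under $C^1$-small perturbations of $g$. The uniform Bernoulli measure of the perturbed subsystem, averaged over $L$ iterates, has entropy at least $h_\nu-\varepsilon$. Its function $\sigma$ is at most $\sigma_\nu+\varepsilon$. Thus $\dim_L$ is lower semicontinuous.

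### Exponents and constants

Assume (1). Choose a non-integer $s\in(d-\dim_LK',\dim_LK)$, put $k=\lceil s\rceil$, and take $s'$ slightly larger than $d-s$. Then
$$k-1<s<k,\qquad d-k<s'<d-k+1,\qquad s+s'>d.\tag{2}$$
There are ergodic measures with $h_\nu>\sigma_\nu(s)$ and $h_{\nu'}>\sigma_{\nu'}(s')$. Every construction for $K$ is also made for $K'$, with primes and with $k'=d-k+1$.

Normalize by setting $h=h_\nu/\chi_k$ and $\sigma=\sigma_\nu/\chi_k$. The function $m\mapsto\sigma(m)+\sigma'(d-m)$ is convex and takes equal values at $k-1$ and $k$. Hence
$$\Sigma:=\min_{0\le m\le d}\big(\sigma(m)+\sigma'(d-m)\big)\quad\text{is attained at }m=k-1\text{ and }m=k.\tag{3}$$

The *structural constants* $C,C_0,C_1,\dots$ depend only on the original maps and on $r,\nu,\nu',s,s'$. We choose, in this order:

1. a small $\beta>0$;
2. $\varepsilon=1/M$, with $M$ an integer, so that every quantity $C\varepsilon$ below is much smaller than $\alpha\beta$ and $\min(h,h')\beta$;
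3. the remaining objects of Sections 2 and 3;
4. a large integer $n$.

Constants in $O(\cdot)$ may depend on everything chosen before $n$. We write $X\preceq Y$ if $X\le e^{C\varepsilon n}Y$ for large $n$, uniformly in all later choices. In particular $O(1)\preceq1$.

Apply Lemma 1 with tolerance $\varepsilon\chi_k$. For a word $w=a_1\cdots a_j$, put $f_w=f_{a_1}\circ\cdots\circ f_{a_j}$ and define its *length* as $|w|=jL\chi_k$. Name three letters $0,1,2$ and call the others *ordinary*. A *block* is a word $1a_1\cdots a_j2$ with all $a_i$ ordinary.

We write $B(R)$ and $\mathbb B(R)$ for the closed balls about the origin in $\mathbb R^d$ and $\mathbb R^{2d}$.

After an arbitrarily small perturbation, $g$ is $C^\infty$. Let $p$ be the fixed point of $f_0$. By (c), a further perturbation near $p$ makes $A=Df_0(p)$ nonresonant. A smooth nonresonant contraction is smoothly linearizable [St]. So there is a chart
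$$\varphi:B(100)\to\operatorname{int}U,\qquad\varphi(0)=p,\qquad f_0\circ\varphi=\varphi\circ A.$$
We may *shrink* it by precomposing with a contracting homothety. If $l$ is the length of one letter, then $\|A\|\le e^{-l/C}$ and $\|A^{-1}\|\le e^{Cl}$.

**Lemma 2.** *There is a structural $C_0\ge1$ with the following property. For finitely many blocks $w$, let $T_w:U\to U$ be smooth and equal to the identity near $\partial U$. Suppose $\|T_w-\mathrm{id}\|_{C^r}\le\epsilon_0e^{-C_0|w|}$, with $\epsilon_0$ small. Then some smooth $\tilde g$ with $\|\tilde g-g\|_{C^r}=O(\epsilon_0)$ has branches satisfying*
$$\tilde f_w=f_w\circ T_w,\qquad\tilde f_0=f_0,\qquad\tilde f_a(U)=f_a(U).$$

*Proof.* No block is a prefix of another, so the sets $f_w(U)$ are disjoint. Put $\psi=f_wT_wf_w^{-1}$ on $f_w(U)$, and $\psi=\mathrm{id}$ elsewhere. On $f_w(U)$,
$$\psi-\mathrm{id}=(f_wT_w-f_w)\circ g^{|w|/\chi_k}.$$
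Compositions of a fixed finite family of smooth contractions are uniformly bounded in $C^{r+1}$. Right composition with $g$ multiplies $C^r$ norms by at most a structural constant. Thus $\|\psi-\mathrm{id}\|_{C^r}=O(\epsilon_0)$ for suitable $C_0$.

Set $\tilde g=g\circ\psi^{-1}$. By (c), $\tilde f_a=\psi f_a$. Since $\psi$ is supported in $f_1(U)$, only the branch $f_1$ changes. Hence $\tilde f_w=\psi f_w$ for every block. ∎

**Lemma 3.** *Let $\tilde g$ be $C^2$-close to $g$, let $|w|\le2n$, and put $f=\tilde f_w$. On $U$, for $0\le m\le d$,*
$$e^{-\sigma(m)|w|}\preceq\|\Lambda^mDf\|\preceq e^{-\sigma(m)|w|},\qquad \operatorname{Lip}(\Lambda^mDf)\preceq e^{-\sigma(m)|w|}.\tag{4}$$
*Moreover,*
$$\sup_y\int_U|f(x)-y|^{-s}\,dx\preceq e^{\sigma(s)|w|}.\tag{5}$$

*Proof.* The norm bounds are (b). Write $Df(x_0)=\mathsf B_1\cdots\mathsf B_j$ by the chain rule. For $x,\tilde x\in U$ within $\varrho$ of $x_0$, the mean value formula, applied letter by letter, gives
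$$f(x)-f(\tilde x)=\bar{\mathsf B}_1\cdots\bar{\mathsf B}_j(x-\tilde x),\qquad\|\bar{\mathsf B}_i-\mathsf B_i\|=O(\varrho\lambda^{j-i}).$$
For $x=\tilde x$, the product is $Df(x)$. For small $\varrho$, all $\bar{\mathsf B}_i$ lie in $\mathcal O$. Telescoping and (b) then give
$$\|\Lambda^m(\bar{\mathsf B}_1\cdots\bar{\mathsf B}_j)-\Lambda^mDf(x_0)\|\preceq\varrho\, e^{-\sigma(m)|w|}.$$
This proves (4).

Choose $\varrho\succeq1$ so that the left side is at most $\frac12\|\Lambda^mDf(x_0)\|$. Let $W$ be spanned by the top $m$ right singular vectors of $Df(x_0)$, and let $\pi$ be the orthogonal projection onto $Df(x_0)W$. Then
$$\big|\det(\pi\bar{\mathsf B}_1\cdots\bar{\mathsf B}_j|_W)\big|\ge\tfrac12\|\Lambda^mDf(x_0)\|.$$
So on each slice of $U\cap B(x_0,\varrho)$ parallel to $W$, the map $\pi f$ is injective and has Jacobian $\succeq e^{-\sigma(m)|w|}$. Covering $U$ by $\preceq1$ such balls yields
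$$\operatorname{Leb}\{x\in U:|f(x)-y|\le R\}\preceq R^me^{\sigma(m)|w|}.$$
Integrate against $R^{-s-1}dR$, using $m=k$ for $R\le e^{-|w|}$ and $m=k-1$ otherwise. Since $\sigma$ has slope $1$ on $[k-1,k]$, this gives (5). ∎

## 3. Discs

For a $d$-plane $V\subset\mathbb R^d_x\times\mathbb R^d_y$, let $\omega_V$ be the unit decomposable $d$-covector with kernel $V$. It is defined up to sign. We use the metric $\angle(V,W)=\min_\pm|\omega_V\pm\omega_W|$. For invertible $\mathsf B$, the covector $\omega_{\mathsf B^{-1}V}$ is the normalization of $\mathsf B^*\omega_V$.

Let $\omega^m$ be the component of $\omega$ with $m$ factors $dx_i$ and $d-m$ factors $dy_i$. Product maps preserve this decomposition. Call $V$ *$q$-balanced* if $|\omega_V^{k-1}|\ge q$ and $|\omega_V^k|\ge q$.

**Lemma 4.** *There is $b>0$ such that, for every $q>0$ and every $q$-balanced $V$, some $E=A^j\times A'^{j'}$ with $j,j'\ge0$ makes $E^{-1}V$ $2b$-balanced and satisfies $\|E^{-1}\|=O(q^{-C})$.*

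*Proof.* By approximation, assume that $V=\{y=\mathsf Bx\}$, where $\mathsf B$ has singular values $s_1\ge\dots\ge s_d>0$. In singular coordinates, $\omega_V$ is proportional to $\bigwedge_i(dy_i-s_i\,dx_i)$. Thus $|\omega_V^m|$ is comparable to $s_1\cdots s_m$ times a factor independent of $m$. It follows that $q/C\le s_k\le C/q$. Conversely, if $s_k$ lies in a fixed compact subset of $(0,\infty)$, the plane is uniformly balanced.

The plane $E^{-1}V$ is the graph of $A'^{-j'}\mathsf BA^j$. Each factor $A$ multiplies $s_k$ by a number in $[e^{-Cl},e^{-l/C}]$, and each factor $A'^{-1}$ increases it similarly. Apply the appropriate factor until $s_k$ first crosses $1$. ∎

**The initial position.** Preimages of $p$ are dense in $K$. Choose inverse branches $f_\circ,f'_\circ$ of iterates of $g,g'$ that send $p,p'$ very near the original intersection point. Put
$$\iota=f_\circ\varphi,\qquad\iota'=f'_\circ\varphi',\qquad t_*=\iota(0)-\iota'(0).$$
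Then $t_*$ is as small as we wish.

Let $\Pi(z)$ be the kernel of the derivative of $(x,y)\mapsto\iota(x)-\iota'(y)$ at $z$. The plane $\Pi(0)$ is the graph of an invertible map. It does not change when both charts are shrunk by the same factor. Decrease $b$ so that $\Pi(0)$ is $2b$-balanced, and then fix $\kappa>0$ much smaller than $b$.

Now shrink both charts so that the following hold, together with their primed versions.

**(I1)** $\Pi$ is $\kappa/100$-Lipschitz on $\mathbb B(50)$.

**(I2)** For each $t^1\in B(3)$, some smooth diffeomorphism $H$, as $C^r$-close to the identity as we wish, satisfies $H\iota(x)=\iota(x-t^1)$ on $B(50)$.

**(I3)** The perturbations of Lemma 2 along sufficiently long blocks leave $\iota$ unchanged.

For (I2), cut off a small translation in the unshrunk chart. For (I3), the images of long blocks accumulate only on the compact set of points coded by $1$ followed by ordinary letters. By (c), no orbit starting in this set reaches $p$. So this set is at positive distance from the finite forward orbit of $\iota(0)$.

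**Definition.** A *disc* is a $C^1$ graph $\Gamma=\{v+\gamma(v):v\in V,\ |v|\le10\}$, where $V$ is $b$-balanced, $\gamma$ takes values in $V^\perp$, $\gamma(0)=0$, $D\gamma(0)=0$, and
$$\angle(T_z\Gamma,T_{\tilde z}\Gamma)\le\kappa|z-\tilde z|^\alpha\qquad(z,\tilde z\in\Gamma).\tag{6}$$
Thus $\|D\gamma\|\le C\kappa$, $\Gamma\subset\mathbb B(11)$, and all tangent planes are $b/2$-balanced. For two discs put
$$\Delta(\Gamma,\tilde\Gamma)=\sup_{z\in\Gamma,\ \tilde z\in\tilde\Gamma}\big(\angle(T_z\Gamma,T_{\tilde z}\tilde\Gamma)-|z-\tilde z|\big)\ge0.$$
This is not a metric, but it controls closeness. We use two elementary facts.

**(D1)** Suppose a relatively closed $C^1$ $d$-submanifold of $\operatorname{int}\mathbb B(12)$ passes through $0$, has a $b$-balanced tangent plane there, and satisfies (6). Then it contains a unique disc. To see this, continue the implicit function along rays; its slope stays below $C\kappa$.

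**(D2)** If $\Delta=\Delta(\Gamma,\tilde\Gamma)$ is small, then for each $z\in\Gamma\cap\mathbb B(7)$ there is $\tilde z\in\tilde\Gamma$ with
$$|z-\tilde z|+\angle(T_z\Gamma,T_{\tilde z}\tilde\Gamma)=O(\Delta).$$
Indeed, both discs contain graphs $\gamma,\tilde\gamma$ over the ball of radius $8$ in $T_0\Gamma$. These vanish at $0$ and satisfy $\|D\gamma-D\tilde\gamma\|\le C(|\gamma-\tilde\gamma|+\Delta)$ pointwise. Apply Gronwall's inequality along rays.

## 4. The perturbations and the energy bound

The number of blocks of length $x+O(1)$ is at least a constant times $e^{(h-\varepsilon)x}$. We can therefore choose:

- disjoint sets $W_0,\dots,W_M$ of blocks of length $\varepsilon n+O(1)$, each of size at least a constant times $e^{(h-\varepsilon)\varepsilon n}$;
- distinct blocks $v_1,\dots,v_{2I}$ of length $\beta n+O(1)$, where $I=\lceil e^{\min(h,h')\beta n/2}\rceil$;
- $N$ with $|0^N|=C_1\beta n+O(1)$, where $C_1$ is large enough that $\|A^N\|\le e^{-2C_0\beta n}$;
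- $j_0=O(1)$ with $f_0^{j_0}(U)\subset\varphi(B(1/2))$.

We use the same $C_0,C_1$ for both Cantor sets. Put $\eta=e^{-2C_0\varepsilon n}$. Fix a closed ball $U^-\subset\operatorname{int}U$ containing all $f_a(U)$ in its interior. We prescribe three kinds of perturbation.

1. For $w\in W_1\cup\dots\cup W_M$, let $T_w(x)=x+\tau_w$ on $U^-$, with $|\tau_w|\le\eta$.

2. For $c\in W_0$, let $T_c$ agree on $U^-$ with an *admissible similarity*
$$T(x)=Y(\eta X)x+\eta\tau,\qquad Y(X)=(1+X_0)(\mathrm{Id}+X_1)(\mathrm{Id}-X_1)^{-1}.$$
Here $X=(X_0,X_1)\in\mathbb R\times\mathfrak{so}(d)$ and $|X|,|\tau|\le1$. A *random* admissible similarity has $X,\tau$ independent and uniform.

3. Let $T_{v_i}\varphi(x)=\varphi(x-A^N\zeta_i^1)$ on $B(1)$, where $\zeta_i=(\zeta_i^1,\zeta_i^2)\in\mathbb B(10)$. The component $\zeta_i^2$ is used for $K'$.

Extend these maps using fixed cut-off functions. By Lemma 2, every choice of parameters is realized by maps $\tilde g,\tilde g'$. These tend to $g,g'$ in $C^r$ as $n\to\infty$, uniformly in the parameters.

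Let $\mu_i$ be the law of $\tilde f_uf_{v_i}\varphi(A^Nx)$, where $u$ is uniform among the concatenations in $W_1\cdots W_M$ and $x$ is uniform in $B(1/2)$. It depends only on the parameters $\tau_w$. Write
$$\mathcal E_s(\mu)=\iint|x-\tilde x|^{-s}\,d\mu(x)\,d\mu(\tilde x).$$
The next argument adapts those of [Fa, JPS].

**Lemma 5.** *If $\beta$ is small, the $\tau_w$ can be chosen so that $\mathcal E_s(\mu_i)\preceq1$ for at least $I$ indices $i$.*

*Proof.* Take the $\tau_w$ independent and uniform. By Markov's inequality, it suffices to prove $\mathbb E\,\mathcal E_s(\mu_i)\preceq1$ for each $i$. Two independent words $u,\tilde u$ share their first $j$ blocks with probability $\preceq e^{-hj\varepsilon n}$.

Suppose they first differ in block $j+1$, where $u$ has the block $w$. This block occurs nowhere else in either word. Condition on everything except $\tau_w$. The first sample point is the image, under the common prefix, of a random point $f_w(y+\tau_w)\in U$ with density $\preceq1$. The prefix map and the second sample point are fixed. By (5), this case contributes
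$$\preceq e^{-(h-\sigma(s))j\varepsilon n}\le1.$$
There are $M=O(1)$ such cases.

If $u=\tilde u$, use that $f_{v_i}\varphi(A^Nx)$ has density $O(e^{C\beta n})$. By (5), this case contributes $\preceq e^{C\beta n-(h-\sigma(s))n}$. This is at most $1$ when $\beta$ is below a structural constant. ∎

Fix such parameters for both sets. Relabel the good blocks by $i\le I$ and discard the others.

For $\mathbf c=(c,c')\in W_0\times W_0'$, a pair $\mathbf T=T\times T'$ of admissible similarities, and $i\le I$, let $\mathcal F(\mathbf c,\mathbf T,i)$ be the following family of product maps $F:\mathbb B(50)\to\mathbb B(1)$. The first factor is
$$x\mapsto\varphi^{-1}f_0^{j_0}f_c\,T\,\tilde f_uf_{v_i}\varphi(A^Nx),\qquad u\in W_1\cdots W_M,$$
and the second is its primed analogue.

Both factors correspond to words of length $n_1+O(1)$, where $n_1=(1+\varepsilon+\beta+C_1\beta)n<2n$. Put $\Omega=e^{-\Sigma n_1}$. Since
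$$\Lambda^d(\mathsf B\times\mathsf B')=\bigoplus_m\Lambda^m\mathsf B\otimes\Lambda^{d-m}\mathsf B',$$
(3) and (4) give
$$\operatorname{Lip}F\preceq e^{-2\beta n},\qquad\|\Lambda^dDF\|\preceq\Omega,\qquad\operatorname{Lip}(\Lambda^dDF)\preceq\Omega e^{-2\beta n}.\tag{7}$$
For the last bound, write a factor as $f\circ A^N$. The $m$-th exterior power of its derivative is $\Lambda^mDf(A^Nx)\,\Lambda^mA^N$. Apply (4) to both terms; the inner argument contributes the extra factor $\|A^N\|$.

We also have $\|F\|_{C^2}=O(1)$, while $\|(DF)^{-1}\|$ and $\Omega^{-1}$ are $e^{O(n)}$.

## 5. Pulled-back discs have few shapes

Put
$$\Theta=e^{\alpha\beta n/10},\qquad\rho=e^{-n^2},\qquad\delta=e^{-n^4}.$$
A quantity is *negligible* if it is at most $e^{O(n)}\rho$.

A *model* is a map $z\mapsto F(Ez+\xi)-t$ on $\mathbb B(12)$. Here $F$ belongs to any family $\mathcal F(\mathbf c,\mathbf T,i)$, $E=A^j\times A'^{j'}$ with $0\le j,j'\le n$, and $|\xi|,|t|\le5$.

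Let $\Gamma$ be a disc, and let $G$ be $\delta$-close in $C^{1+\alpha}$ to a model. Call $(\Gamma,G)$ *regular* if $G(0)\in\Gamma$ and, for $V=T_{G(0)}\Gamma$,
$$DG(0)^{-1}V\text{ is }b\text{-balanced},\qquad|DG(0)^*\omega_V|\ge\Omega/\Theta.\tag{8}$$

**Lemma 6.** *If $(\Gamma,G)$ is regular, there is a unique disc $\Gamma^+$ with $G(\Gamma^+)\subset\Gamma$. For two regular pairs and points $z\in\Gamma^+$, $\tilde z\in\tilde\Gamma^+$,*
$$\angle(T_z\Gamma^+,T_{\tilde z}\tilde\Gamma^+)\le\Theta^2\angle(T_{Gz}\Gamma,T_{\tilde G\tilde z}\tilde\Gamma)+\tfrac14|z-\tilde z|+e^{O(n)}\big(\|G-\tilde G\|_{C^1}+\delta\big).\tag{9}$$
*In particular, if $\Delta(\Gamma,\tilde\Gamma)$ and $\|G-\tilde G\|_{C^1}$ are negligible, so is $\Delta(\Gamma^+,\tilde\Gamma^+)$.*

*Proof.* The map $G$ is a local diffeomorphism into $\mathbb B(7)$. So $G^{-1}\Gamma$ is a relatively closed submanifold of $\operatorname{int}\mathbb B(12)$. By (7), $\operatorname{Lip}G\le e^{-\beta n}$, $\|\Lambda^dDG\|\preceq\Omega$, and
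$$\|\Lambda^dDG(z)-\Lambda^dDG(\tilde z)\|\le\Omega e^{-\beta n}|z-\tilde z|+O(\delta)|z-\tilde z|^\alpha.$$
For $z,\tilde z\in G^{-1}\Gamma$, (6) gives
$$\angle(T_{Gz}\Gamma,T_{G\tilde z}\Gamma)\le\kappa\Theta^{-10}|z-\tilde z|^\alpha.$$
These estimates and (8) show that the pulled-back covector has norm at least $\Omega/(2\Theta)$ throughout $G^{-1}\Gamma$.

Now use $\big|u/|u|-v/|v|\big|\le2|u-v|/|u|$. The angle between the tangent planes at $z\in G^{-1}\Gamma$ and $\tilde z\in\tilde G^{-1}\tilde\Gamma$ is at most
$$\frac{4\Theta}{\Omega}\Big(\|\Lambda^dDG(z)\|\,\angle(T_{Gz}\Gamma,T_{\tilde G\tilde z}\tilde\Gamma)+\|\Lambda^dDG(z)-\Lambda^dD\tilde G(\tilde z)\|\Big).$$
When the two pairs coincide, this is $O(\Theta^{-8})|z-\tilde z|^\alpha$, so (D1) gives $\Gamma^+$. In general it gives (9). The last assertion follows from $|Gz-\tilde G\tilde z|\le e^{-\beta n}|z-\tilde z|+\|G-\tilde G\|_{C^0}$. ∎

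Let $\mathcal S_0$ be the set of discs satisfying $\angle(T_z\Gamma,\Pi(z))\le\delta$ at every point. Let $\mathcal S$ consist of all discs obtained from $\mathcal S_0$ by finitely many operations $\Gamma\mapsto\Gamma^+$, including none. This family does not depend on the eventual choice of the $T_c$ or $\zeta_i$.

**Lemma 7.** *The family $\mathcal S$ can be partitioned into at most $\exp(n^7)$ classes such that $\Delta(\Gamma,\tilde\Gamma)\le\rho$ within each class.*

*Proof.* For each $\Gamma\in\mathcal S$, fix a history and read it backwards: $\Gamma=\Gamma_0,\Gamma_1,\dots,\Gamma_m$, where $(\Gamma_j,G_j)$ is regular and $\Gamma_j^+=\Gamma_{j-1}$. Stop at $m=n^2$, or earlier on reaching $\mathcal S_0$. Record:

- the number $m$;
- each $G_j$, to accuracy $O(\delta)$ in $C^1$;
- the tangent plane of $\Gamma_m$ at $G_m\cdots G_1(0)$, to accuracy $\delta$.

The models form $e^{O(n)}$ families. Each family depends, in a uniformly Lipschitz way in $C^1$, on boundedly many bounded parameters. Thus there are $\exp(O(n^6))$ possible records.

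Take two discs with the same record, and points $z,\tilde z$ on them. Their successive images satisfy
$$|z_j-\tilde z_j|\le e^{-j\beta n}|z-\tilde z|+O(\delta).$$
Let $a_j$ be the angle between the tangent planes at $z_j$ and $\tilde z_j$. Iterating (9) gives
$$a_0\le\Theta^{2m}a_m+\tfrac12|z-\tilde z|+e^{O(n^3)}\delta.$$
If $m=n^2$, then (6) and the recorded plane give $a_m\le\Theta^{-10m}+\delta$. Otherwise, (I1) gives $a_m\le\frac12|z_m-\tilde z_m|+2\delta$. In both cases $a_0\le|z-\tilde z|+\rho$. ∎

## 6. A Marstrand estimate for all shapes

Let $Q=e^{C_2\varepsilon n}$, where the structural constant $C_2$ is fixed in the next proof. Let $|t|\le5$ and $\ell\in\{1,2,3\}$. An *$\ell$-hit* of $F$ on $(\Gamma,t)$ is a point $\xi\in\mathbb B(\ell)$ with $F(\xi)\in\Gamma+t$ and
$$|(DF(\xi)^*\omega_V)^m|\ge\frac{\Omega}{\ell Q}\quad(m=k-1,k),\qquad V=T_{F(\xi)-t}\Gamma.\tag{10}$$

Hits persist in the following sense.

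**(P)** If $\ell\le2$ and $\Delta(\Gamma,\tilde\Gamma)+|t-\tilde t|$ is negligible, every $\ell$-hit on $(\Gamma,t)$ is negligibly close to an $(\ell+1)$-hit on $(\tilde\Gamma,\tilde t)$.

Indeed, (D2) gives a point of $\tilde\Gamma+\tilde t$ negligibly close to $F(\xi)$, with a negligibly close tangent plane. Apply the local inverse of $F$. It is defined on a ball of radius $e^{-O(n)}$ and is $e^{O(n)}$-Lipschitz.

**Lemma 8.** *There is $\vartheta\succeq1$ with the following property. Fix a disc $\Gamma$ and a pair $\mathbf c$, and let $T,T'$ be independent random admissible similarities. With probability at least $1/3$,*
$$\sum_{i\le I}\operatorname{Leb}\{t\in\mathbb B(3):\text{some }F\in\mathcal F(\mathbf c,\mathbf T,i)\text{ has a 1-hit on }(\Gamma,t)\}\ge\vartheta I.\tag{11}$$

*Proof.* Write $\Gamma$ as the graph of $\gamma$ over $V_0=T_0\Gamma$. Let $\pi,\pi^\perp$ be the orthogonal projections onto $V_0,V_0^\perp$. Fix $i$ and $t_1\in V_0$ with $|t_1|\le1$. On $\mathbb B(1)$ define
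$$\Phi(z)=\pi^\perp z-\gamma(\pi z-t_1).$$
Then $z\in\Gamma+t_1+\Phi(z)$ and $|t_1+\Phi(z)|\le3$. The tangent plane of this translate at $z$ is $\ker D\Phi(z)$.

A *sample* consists of uniform words $u,u'$ and a uniform point $\xi\in B(1/2)\times B(1/2)$. For fixed $\mathbf T$, the law of $F(\xi)$ is
$$\mathfrak m=(\Psi\circ\mathbf T)_*(\mu_i\times\mu_i'),$$
where $\Psi$ is the product of $\varphi^{-1}f_0^{j_0}f_c$ and its primed analogue. The map $\Psi$ is bi-Lipschitz with constants $\preceq1$.

*Step 1: an $L^2$ bound.* The map $X\mapsto Y(X)v$ is a submersion at $0$, uniformly over unit vectors $v$. Thus, for $x\ne\tilde x$, the vector $Tx-T\tilde x$ has density $O((\eta|x-\tilde x|)^{-d})$, and its norm is comparable to $|x-\tilde x|$. Given $X$, the point $Tx$ has density $O(\eta^{-d})$.

The joint density of $(Tx,T\tilde x)$ at $(x_1,\tilde x_1)$ is therefore $\preceq|x-\tilde x|^{-s}|x_1-\tilde x_1|^{s-d}$. By Lemma 5 and independence, $\mathbb E(\mathfrak m\times\mathfrak m)$ has density
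$$\preceq|x-\tilde x|^{s-d}\,|y-\tilde y|^{s'-d}$$
at $z=(x,y)$, $\tilde z=(\tilde x,\tilde y)$.

Let $m\in\{k-1,k\}$. Since $V_0$ is balanced, $\pi^\perp$ has determinant of modulus at least $b/C$ on some coordinate $d$-plane with $m$ directions in the $x$ factor. Since $\kappa\ll b$, the map $\Phi$ is uniformly bi-Lipschitz on all parallel slices. For fixed $z$, Fubini's theorem gives
$$\operatorname{Leb}\{\tilde z:|x-\tilde x|\le a,\ |y-\tilde y|\le a',\ |\Phi(z)-\Phi(\tilde z)|\le R\}=O(R^da^{d-m}a'^m).$$
Sum over dyadic $a,a'\le2$, using $m=k$ when $a'\le a$ and $m=k-1$ otherwise:
$$R^{-d}\,\mathbb E(\mathfrak m\times\mathfrak m)\{|\Phi(z)-\Phi(\tilde z)|\le R\}\preceq\sum_{a'\le a}a^{s-k}a'^{\,s'-d+k}+\sum_{a<a'}a^{s-k+1}a'^{\,s'-d+k-1}.$$
Both sums converge by (2). The left side bounds, up to a constant, the expected squared $L^2$ norm of $\Phi_*\mathfrak m$ averaged over balls of radius $R/2$. Let $R\to0$ and use Fatou's lemma. Almost surely $\Phi_*\mathfrak m$ has an $L^2$ density, and $\mathbb E\|\Phi_*\mathfrak m\|_2^2\preceq1$. Hence $\|\Phi_*\mathfrak m\|_2^2\preceq1$ with probability at least $4/5$.

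*Step 2: general position.* Fix a sample and $m\in\{k-1,k\}$. Write $F=\Psi\circ\mathbf T\circ F_0$, $z_0=F_0(\xi)$ and $z_1=\mathbf Tz_0$. Let $\omega$ be the unit covector of $\ker D\Phi(\Psi z_1)$, and put $\omega_1=D\Psi(z_1)^*\omega$. This covector depends only on $z_1$, and $|\omega_1^m|\succeq1$.

By (3), (4) and singular value decomposition, $DF_0(\xi)$ maps some unit $d$-vector of bidegree $(m,d-m)$ to a multiple $\succeq\Omega$ of $e\wedge e'$. Here $e,e'$ are unit decomposable multivectors in the two factors, independent of $\mathbf T$. Consequently
$$|(DF(\xi)^*\omega)^m|\succeq\Omega\,|J(\eta X,\eta X')|,$$
where
$$J(X,X')=\det(\mathrm{Id}-X_1)^d\det(\mathrm{Id}-X_1')^d\;\frac{\omega_1^m}{|\omega_1^m|}\big(Y(X)e\wedge Y(X')e'\big).$$

For fixed $z_1$, the function $J$ is a polynomial whose degree is bounded in terms of $d$. It is nonzero, because Cayley transforms are dense in $SO(d)$ and rotations carry $e,e'$ to any coordinate multivectors, up to sign. By compactness, its coefficient norm is bounded below by a dimensional constant. So $(X,X')\mapsto J(\eta X,\eta X')$ has coefficient norm $\succeq1$.

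For polynomials of bounded degree and coefficient norm one, the measure of the subset of a fixed ball where the modulus is at most $\epsilon'$ tends to zero with $\epsilon'$. This is uniform, again by compactness. Also, the random vector $(X,X',(z_1-z_0)/\eta)$ has bounded density and bounded support, uniformly in $n$.

Integrate first with $z_1$ fixed. For a suitable structural $C_2$, condition (10), with $\ell=1$ and $t=t_1+\Phi(F(\xi))$, then fails with probability at most $1/10$. By Markov's inequality, with probability at least $4/5$ it holds for at least half of the samples.

*Step 3.* With probability greater than $1/2$, the conclusions of both steps hold. The set of $t_2\in V_0^\perp$, $|t_2|\le2$, for which there is a 1-hit on $(\Gamma,t_1+t_2)$ then has $\Phi_*\mathfrak m$-measure at least $1/2$. By Cauchy–Schwarz, its $d$-dimensional Lebesgue measure is $\succeq1$.

It follows that, with probability at least $1/3$, this lower bound holds for at least a quarter of the pairs $(i,t_1)$. Integrating over $t_1$ and summing over $i$ gives (11). ∎

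Choose $n^8$ pairs $\mathbf c=(c,c')$ with no repeated blocks, and assign independent random similarities $\mathbf T_{\mathbf c}$ to them. Choose one disc from each class of Lemma 7. The probability that one of these discs fails (11) for every $\mathbf c$ is at most
$$\exp(n^7)(2/3)^{n^8}<1.$$
Fix a choice without failure, and put $\mathcal F_i=\bigcup_{\mathbf c}\mathcal F(\mathbf c,\mathbf T_{\mathbf c},i)$.

Let $\vartheta_1=\vartheta/(2\operatorname{Leb}\mathbb B(3))$. For $\ell=2,3$, let $\mathcal G_\ell$ be the set of $(\Gamma,t)\in\mathcal S\times\mathbb B(\ell+1)$ such that at least $\vartheta_1I$ of the families $\mathcal F_i$ contain a map with an $\ell$-hit on $(\Gamma,t)$. These sets do not depend on the $\zeta_i$.

By (P), every $\Gamma\in\mathcal S$ satisfies (11), for some $\mathbf c$, with 2-hits in place of 1-hits. Therefore
$$\operatorname{Leb}\{t:(\Gamma,t)\in\mathcal G_2\}\ge\vartheta/2\qquad\text{for every }\Gamma\in\mathcal S.\tag{12}$$
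Property (P) also gives
$$(\Gamma,t)\in\mathcal G_2,\quad\tilde\Gamma\in\mathcal S,\quad\Delta(\Gamma,\tilde\Gamma)+|t-\tilde t|\text{ negligible}\quad\Longrightarrow\quad(\tilde\Gamma,\tilde t)\in\mathcal G_3.\tag{13}$$

## 7. Proof of Theorem A

For $F\in\mathcal F_i$ and $E=A^j\times A'^{j'}$ with $0\le j,j'\le n$, define the *transition map*
$$P(z)=F(Ez-\zeta_i),\qquad z\in\mathbb B(30).$$
Its first factor is $\varphi^{-1}\tilde f_w\varphi$ for the word $w=0^{j_0}c\,u\,v_i\,0^{N+j}$, and similarly for its second factor. So the transition maps are finitely many products of actual inverse branches of the perturbed systems.

**Choice of the $\zeta_i$.** Partition $\mathcal G_3$ according to the class of $\Gamma$ and a cube of diameter $\rho$ containing $t$. There are at most $\exp(n^8)$ nonempty cells. Choose a representative $(\Gamma,t)$ in each.

Fix a representative. For each of at least $\vartheta_1I$ indices $i$, choose $F\in\mathcal F_i$ with a 3-hit $\xi$, and let $V=T_{F(\xi)-t}\Gamma$. By (7) and (10), the plane $DF(\xi)^{-1}V$ is $q$-balanced for some $q\succeq1$. Lemma 4 supplies $E$ with $\|E^{-1}\|\preceq1$; in particular $j,j'\le n$. Put
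$$G(z)=F(Ez+\xi)-t.$$
Then $DG(0)^{-1}V$ is $2b$-balanced and $|DG(0)^*\omega_V|\succeq\Omega$. So (8) holds with a factor $2$ to spare, and Lemma 6 gives $\Gamma^+\in\mathcal S$. None of these choices involves the $\zeta_i$.

Put $t^+=E^{-1}(\xi+\zeta_i)$. Call the index $i$ *successful* if $(\Gamma^+,t^+)\in\mathcal G_2$. In that case
$$G(z)=P(z+t^+)-t.$$

Take the $\zeta_i$ independent and uniform in $\mathbb B(10)$. Success means that $\zeta_i$ belongs to
$$E\{t':(\Gamma^+,t')\in\mathcal G_2\}-\xi\subset\mathbb B(6).$$
By (12), this set has measure at least $|\det E|\,\vartheta/2\succeq1$. The events for different $i$ are independent. So the probability that some representative has no successful index is at most
$$\exp(n^8)\exp(-e^{-C\varepsilon n}I).$$
This tends to zero, since $C\varepsilon<\min(h,h')\beta/2$. Fix the $\zeta_i$ so that every representative has a successful index. This determines $\tilde g,\tilde g'$ and their Cantor sets $\tilde K,\tilde K'$.

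**Recurrence.** Let $\hat g,\hat g'$ be so $C^{1+\alpha}$-close to the smooth maps $\tilde g,\tilde g'$ that the continuation $\hat P$ of every transition map is $\delta$-close to $P$ in $C^{1+\alpha}$.

*Claim. For every $(\tilde\Gamma,\tilde t)\in\mathcal G_3$, there are $\hat P$ and $(\tilde\Gamma^+,\tilde t^+)\in\mathcal G_3$ with $\hat P(\tilde\Gamma^++\tilde t^+)\subset\tilde\Gamma+\tilde t$.*

Take the representative $(\Gamma,t)$ of the cell of $(\tilde\Gamma,\tilde t)$, and the data of a successful index. Apply (D2) and the local inverse of $\hat P$, as in (P). This gives $\tilde t^+$ negligibly close to $t^+$ with $\hat P(\tilde t^+)\in\tilde\Gamma+\tilde t$. The tangent plane at this point is negligibly close to $V$.

The map $\tilde G(z)=\hat P(z+\tilde t^+)-\tilde t$ is $\delta$-close to the model with parameters $E\tilde t^+-\zeta_i$ and $\tilde t$. It is also negligibly $C^1$-close to $G$. The spare factor in (8) shows that $(\tilde\Gamma,\tilde G)$ is regular. Lemma 6 gives $\tilde\Gamma^+\in\mathcal S$ with $\Delta(\Gamma^+,\tilde\Gamma^+)$ negligible. Now (13) proves the claim.

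Iterate the claim from any $(\Gamma_0,t_0)\in\mathcal G_3$. This gives points $\hat P_1\cdots\hat P_j(t_j)$ in the compact set $\Gamma_0+t_0$. Their images in the charts converge to points of the limit sets of the two perturbed subsystems. Thus
$$\Gamma_0+t_0\text{ contains a point }(x,y)\text{ with }\varphi(x)\in\hat K,\ \varphi'(y)\in\hat K'.\tag{14}$$

**Conclusion.** By (I1) and (D1), the manifold $\{\iota(x)-\iota'(y)=t_*\}$ contains a disc $\Gamma_*\in\mathcal S_0$. By (12), there is $t=(t^1,t^2)$ with $(\Gamma_*,t)\in\mathcal G_2$. Take $H,H'$ from (I2) for $t^1,t^2$.

Let $\hat\iota,\hat\iota'$ be the continuations of $\iota,\iota'$. As $(\hat g,\hat g')\to(\tilde g,\tilde g')$, property (I3) gives
$$H\hat\iota(x)-H'\hat\iota'(y)\longrightarrow\iota(x-t^1)-\iota'(y-t^2)\qquad\text{in }C^{1+\alpha}.$$
By (I1) and (D1), for sufficiently close $\hat g,\hat g'$, the level $t_*$ of the left side contains $\hat\Gamma+\hat t$, with $\hat\Gamma\in\mathcal S_0$ and $|\hat t-t|\le\delta$. Since $\Delta(\Gamma_*,\hat\Gamma)\le2\delta$, (13) gives $(\hat\Gamma,\hat t)\in\mathcal G_3$.

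Inverse branches preserve the Cantor sets, so (14) yields
$$H(\hat K)\cap\big(H'(\hat K')+t_*\big)\ne\emptyset.$$
Conjugation by a fixed smooth diffeomorphism is continuous in $C^{1+\alpha}$. Hence $\big(H(\tilde K),H'(\tilde K')+t_*\big)$ has $C^{1+\alpha}$-stable intersection. All perturbations were arbitrarily $C^r$-small. This proves the first assertion.

**The locally self-similar case.** Here no preliminary perturbation near $K$ is needed. We take $\varphi$ affine and $H$ a translation. Every $T_w$ can be obtained by cutting off a similarity on $U^-$.

Since $K$ is totally disconnected, the cut-off function can be chosen to take only the values $0$ and $1$ near $K$. A point of $\tilde K\cap f_w(U)$ has the form $\tilde f_w(y)$ with $y\in\tilde K$, and $T_w$ is a similarity near $y$. So $\tilde K$ is locally self-similar. By Bowen's formula, its Hausdorff and box dimensions equal the zero of the pressure function $s\mapsto P_{\rm top}(-s\log\|D\tilde g\|)$. This zero depends continuously on $\tilde g$ in $C^1$.

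To restore the dimension, fix one additional block $w_*$, independent of $n$ and long enough for (I3). Let $T_{w_*}$ be a homothety of ratio $e^\theta$, cut off in the same way, with $|\theta|\le\theta_0$ and $\theta_0$ small. This changes neither $\iota$ nor any transition map. So stable intersection holds for every such $\theta$.

On its own, this perturbation adds $\theta$ to $-\log\|Dg\|$ on a nonempty clopen subset of the subshift, and changes nothing elsewhere. The dimensions at $\theta=\pm\theta_0$ therefore lie strictly on opposite sides of $\dim_HK$. For large $n$, this remains true with the other perturbations included. The intermediate value theorem gives the required $\theta$. Do the same for $K'$. ∎

## 8. Proofs of Corollary B and Theorem C

*Proof of Corollary B.* Condition (1) is open because $\dim_L$ is lower semicontinuous. Stable intersection is an open condition on $(K,K',t)$. For any $t\in K-K'$, Theorem A applied to $(K,K'+t)$ gives nearby pairs for which $t$ is stable. This proves the open and dense statement.

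For each closed rational ball $B$, consider the pairs for which either $K-K'$ misses $B$, or the concentric ball of twice the radius contains a stable translation. This set is open, and it is dense by the same argument. The intersection over all $B$ is the required residual set. ∎

*Proof of Theorem C(i).* Let $d\ge3$. Let $K_0\subset\mathbb R^{d-1}$ be the product of $d-1$ central Cantor sets of ratio $\lambda_0<1/2$, generated by maps $x\mapsto\lambda_0x+v_a$. For $\lambda_0$ near $1/2$, we have $\dim_HK_0>d/2$. The maps
$$f_a(x,y)=(\lambda_0x+v_a,\lambda_1y),\qquad0<\lambda_1<\lambda_0,$$
on $[0,1]^{d-1}\times[-1,1]$ generate the regular Cantor set $K=K_0\times\{0\}$. It is bunched if $\lambda_1>\lambda_0^{1+\alpha}$.

Let $\tilde K$ be $C^1$-close to $K$, and consider the cone $\mathcal C=\{|y|\le|x|\}$. Differences of points of $\tilde K$ in distinct first-level pieces lie in $\mathcal C$. Every matrix close to $\operatorname{diag}(\lambda_0,\dots,\lambda_0,\lambda_1)$ preserves $\mathcal C$. By the mean value formula, each $\tilde f_a$ therefore sends pairs with difference in $\mathcal C$ to such pairs.

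It follows that $\tilde K-\tilde K\subset\mathcal C$. Thus $\tilde K\cap(\tilde K+te_d)=\emptyset$ for every $t\ne0$. For smooth $\tilde K$, these translates converge to $\tilde K$ in $C^\infty$ as $t\to0$. So $(\tilde K,\tilde K)$ is not stably intersecting in any regularity. ∎

*Proof of Theorem C(ii).* Run the proof of Theorem A with $K'=K$. Taking $s,s'$ sufficiently near $d/2$, we may use the same measure, subsystem and chart for both factors.

Use disjoint collections of blocks for the two factors; this changes the counts only by constant factors. Lemma 2 then realizes both families of perturbations by a single map $\tilde g$. Choose $\iota(0)\ne\iota'(0)$ close together. The maps $H,H'$ can then be given disjoint supports, and both can be replaced by $H_0=H\circ H'$.

The proof shows that $\big(H_0(\tilde K),H_0(\tilde K)+t_*\big)$ has $C^{1+\alpha}$-stable intersection. ∎
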